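\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bB}{\mathbf B}

\begin{document}

\title{\textbf{A Monge--Amp\`ere Inequality for Gibbs Ensembles of Nonintersecting Paths}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Gibbs ensembles of nonintersecting paths on an arbitrary doubly periodic graph. The graph need not be planar, so the ensembles are in general not determinantal. We prove that the surface tension satisfies $\det D^2\sigma\le\pi^2$ away from the integer slopes. The determinantal ensembles give equality, and thus are the stiffest of all.

It follows that facets occur only at integer slopes, and that the surface tension of the integer-valued Gaussian free field is continuously differentiable at every non-integer slope and every temperature. The same method shows that unfrustrated XY ladders and Bose--Hubbard chains have no plateau at fractional filling. The proof rests on one inequality between partition functions on a cylinder, one of them taken at a complex field.
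\end{abstract}

\section{Introduction}

An ensemble of nonintersecting lattice paths is a Gibbs random field. On a planar graph it is also a determinantal point process. Borodin and Shlosman \cite{BS} studied a family of ensembles with both descriptions, indexed by a point $z$ of the upper half-plane, and derived the Gibbs property from linear relations for the correlation kernel. Most of what is known about the thermodynamics of such systems comes from the determinants. The central fact, due to Kenyon, Okounkov and Sheffield \cite{KOS}, is that for every periodic planar graph the surface tension solves
\begin{equation}\label{KOS}
\det D^2\sigma=\pi^2
\end{equation}
away from the integer slopes. If the paths are allowed to touch, or to jump over each other, the determinants are lost.

The aim of this paper is to find out how much of (\ref{KOS}) is due to the Gibbs property alone. The answer is that the equation becomes an inequality with the same constant. We have three main results.

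\begin{enumerate}
\item On every doubly periodic graph, $\det D^2\sigma\le\pi^2$ away from the integer slopes. No planarity, symmetry or small parameter is assumed.

\item The inequality extends to a class of integer-valued height functions that contains square ice and the discrete Gaussian model. Their surface tension is $C^1$ at every non-integer slope.

\item For the analogous quantum systems on any finite graph, the charge gap never exceeds the neutral gap.
\end{enumerate}

Beyond the solvable cases, the known results are either qualitative or perturbative. For planar height functions with convex interactions, Sheffield \cite{Sh} proved that $\sigma$ is strictly convex and that localized phases have integer slopes. He left the regularity of $\sigma$ at the other slopes open. Strict convexity for dimers on $\Z^3$ is proved in \cite{CSW}. Renormalization gives Gaussian limits for small non-planar perturbations of dimers \cite{GRT}, and for tilted interfaces at low temperature \cite{LL1,LL2}. The closest analogue of our inequality is the theorem of Passare and Rullg{\aa}rd \cite{PR} that the amoeba of a plane curve has area at most $\pi^2$ times that of its Newton polygon. Our models have no spectral curve, and to our knowledge no such bound was known for them. It agrees with the expectation, from Haldane's theory \cite{H}, that bosons with contact repulsion have Luttinger parameter at least one.

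The proof combines two classical devices. One is the switching of paths in a superposition of two matchings, as in Kuo's condensation \cite{Ku}. The other is the twist of Lieb, Schultz and Mattis \cite{LSM}. A maximum principle in the complex field then produces the sharp constant.

\subsection{Path Ensembles and Surface Tension}\label{def}

Take a weighted directed graph. Split each vertex into a black and a white copy joined by an edge of weight $1$, and let each arc run from the white copy of its tail to the black copy of its head. Families of nonintersecting paths and cycles become perfect matchings. We therefore work with matchings from the start.

Let $G$ be a bipartite graph with edge weights $w(e)>0$. We assume that $\Z^2$ acts freely on $G$, preserving colors and weights, with finitely many orbits of vertices and edges. After choosing representatives of the orbits, each vertex $v$ belongs to a \emph{cell} $x(v)\in\Z^2$. For an edge $e$ we put
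\[
d(e)=(d_1(e),d_2(e))=x(\text{black end})-x(\text{white end}),
\]
and we fix an integer $r\ge1$ that bounds all $|d_i(e)|$.

For an invariant probability measure $\mu$ on perfect matchings $M$, define the current and the free energy by
\[
j(\mu)=\sum_e\mu(e\in M)\,d(e),\qquad
F(\mu)=h(\mu)+\sum_e\mu(e\in M)\log w(e).
\]
The sums are over the orbits of edges, and $h$ is the entropy per cell. In the planar case the current is the slope of the height function turned by a right angle. Another choice of representatives shifts it by an integer vector.

The possible currents form a polygon $N$, which we assume to have nonempty interior. In particular, each cell has as many black as white vertices. The \emph{surface tension} and the \emph{pressure} are
\[
\sigma(j)=-\max_{j(\mu)=j}F(\mu),\qquad
R(\bB)=\max_\mu\,[F(\mu)+\bB\cdot j(\mu)].
\]
Since $F$ is affine and upper semicontinuous, these are mutually dual convex functions, and the second maximum is attained at an ergodic measure. The graph of $R$ is the equilibrium crystal shape. We also need the partial Legendre transform
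\[
\Psi(\rho,B)=\max_s\,[Bs-\sigma(\rho,s)],\qquad \rho\in I,\quad B\in\R,
\]
where $I$ is the interior of the projection of $N$ to the first axis. It is concave in $\rho$ and convex in $B$.

We write $\partial\sigma(A)$ for the set of subgradients of $\sigma$ at the points of $A$, and $|\cdot|$ for area. The Monge--Amp\`ere measure $A\mapsto|\partial\sigma(A)|$ equals $\int_A\det D^2\sigma$ when $\sigma$ is smooth.

\subsection{Paths on a Cylinder}\label{cyl}

Let $L\ge1$ and $T\ge r$. Take the quotient of $G$ by the translation $(0,L)$, and keep the vertices with $1\le x_1\le T$. Edges that leave this set become half-edges, which we call left or right \emph{legs}. A \emph{configuration} is a set $M$ of edges and legs covering each vertex exactly once. Its weight is $w(M)=\prod_{e\in M}w(e)$.

Orient all edges and legs from white to black. The \emph{flux} $m(M)$ is the number of right legs of $M$ that point outwards, minus the number that point inwards. Since the cells are balanced, the same net flux crosses every section of the cylinder. For complex $\zeta$ put
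\[
S(M)=\sum_{e\in M}d_2(e),\qquad
Z_m(\zeta)=\sum_{M:\ m(M)=m}w(M)\,e^{\zeta S(M)/L}.
\]

\subsection{Main result}

Let $N^*$ be the interior of $N$ with the points of $\Z^2$ removed.

\begin{theorem}\label{main}
\textbf{i)} If $m$ is not divisible by $L$, then for every real $b$
\begin{equation}\label{key}
|Z_m(b+i\pi)|^2\le4\,Z_{m+1}(b)\,Z_{m-1}(b).
\end{equation}

\textbf{ii)} On the set $\rho\in I\setminus\Z$, $B\in\R$, the function $\Psi$ is a subharmonic function of $B+i\pi\rho$.

\textbf{iii)} For every Borel set $A\subset N^*$,
\begin{equation}\label{MA}
|\partial\sigma(A)|\le\pi^2|A|.
\end{equation}
In particular, $R$ has no facet with gradient in $N^*$, and the set $\partial\sigma(N^*)$, which replaces the amoeba, has area at most $\pi^2|N|$.

\textbf{iv)} If $\sigma$ is not differentiable at $j\in N^*$, then it is affine on a segment joining $j$ to a point of $\Z^2\cup\partial N$. Hence if $\sigma$ is strictly convex in the interior of $N$, it is of class $C^1$ on $N^*$.
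\end{theorem}

\section{Examples}

\textbf{1.} Consider the $\beta$-paths of \cite{BS} with a constant weight: a step is horizontal with weight $1$ or ascending with weight $\beta$. The transfer matrix is an exterior power of a circulant matrix, and
\[
\Psi(\rho,B)=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}\log|1+\beta e^{B+i\theta}|\,d\theta .
\]
This is a harmonic function of $z=e^{B+i\pi\rho}$, which is exactly the parameter of the kernel in \cite{BS}. Part \textbf{ii)} says that for every other ensemble the free energy is subharmonic in the same variable. By (\ref{KOS}), every planar graph gives equality in (\ref{MA}). The constant is therefore optimal, and the integer points, where planar models can have gaseous phases, must be excluded.

\medskip

\textbf{2.} Let the paths make steps of several lengths, with arbitrary periodic weights, and let them pass over each other as long as they share no vertex. Or let them move in a slab made of several coupled layers. Theorem \ref{main} applies as it stands. The number of gaseous facets is at most the number of interior lattice points of $N$, as in the planar theory. In particular, the paths cannot form a gaseous facet with a fractional slope by breaking the translation symmetry.

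Heuristically, height differences at distance $\ell$ have variance $\log\ell/(\pi\sqrt{\det D^2\sigma})$. So (\ref{MA}) says that determinantal ensembles fluctuate least. We do not prove this statement about variances.

\medskip

\textbf{3.} Now let the paths touch. A configuration is then a set of arcs of a periodic directed graph, with as many chosen arcs entering each vertex as leaving it. A construction of Mihail and Winkler \cite{MW} turns this into a matching problem, usually a non-planar one.

Take one white vertex for each arc, placed in the cell of its head. Take $\deg^{\rm in}(v)$ black vertices for each vertex $v$. Join the white vertex of an arc $e$ to all black vertices of its head with weight $1$, and to all those of its tail with weight $w(e)$. Call $e$ chosen if it is matched at its tail. The black vertices of $v$ can be covered exactly when the chosen arcs balance at $v$, and then in $\deg^{\rm in}(v)!$ ways. So the current changes sign and the surface tension changes by a constant. Thus Theorem \ref{main} covers touching paths.

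This includes height functions $\phi:\Z^2\to\Z$ with weight $\prod g(\phi(x+e_i)-\phi(x))$, where
\begin{equation}\label{PF}
\sum_{k\in\Z}g(k)u^k=c\,e^{\gamma^+u+\gamma^-/u}\prod_{n\ge1}(1+\beta_n^+u)(1+\beta_n^-/u)
\end{equation}
and the parameters are nonnegative, summable and not all zero. These are the totally positive sequences of \cite[Section 4]{BS} without the $\alpha$ parameters. The choice $1+u$ gives square ice. The exponential factor gives the dual of the XY model. By Jacobi's triple product, the discrete Gaussian weight $g(k)=e^{-\tau k^2/2}$ has this form for every $\tau>0$.

\begin{corollary}
The surface tension of any height model \textup{(\ref{PF})} satisfies \textup{(\ref{MA})}, and is of class $C^1$, at all non-integer slopes in the interior of its domain.
\end{corollary}

\noindent\emph{Proof.} The sequence $g$ is log-concave. We use two results of \cite[Chapters 6 and 8]{Sh}, valid in the interior of the domain of $\sigma$. First, $\sigma$ is strictly convex. Second, $-\sigma(p)$ is the limit of $\ell^{-2}\log Z_\ell(p)$, where $Z_\ell(p)$ is the partition function of an $\ell\times\ell$ box with boundary values $\lfloor p\cdot x\rfloor$.

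Suppose first that the product is finite and $\gamma^\pm=0$. Across each edge of $\Z^2$ put one dual arc for each factor, with weight $\beta^\pm_n$ and direction given by the sign. Height functions are then the net flows of touching paths, and (\ref{MA}) follows.

In general, truncate the product and replace $e^{\gamma u}$ by $(1+\gamma u/n)^n$. The resulting weights $g_n$ increase to $g$, so $\sigma_n\ge\sigma$. For rational $p$ with $\ell p\in\Z^2$, tiling the plane by boxes gives $-\sigma_n(p)\ge\ell^{-2}\log Z_{\ell,n}(p)$. Letting $n\to\infty$ and then $\ell\to\infty$ shows that $\sigma_n(p)\to\sigma(p)$. Monge--Amp\`ere measures are weakly continuous under convergence of convex functions \cite{F}, so (\ref{MA}) persists. Differentiability follows from strict convexity as in Section \ref{diff}. $\square$

\medskip

For the discrete Gaussian model, adding an integer linear function to $\phi$ shows that $\partial\sigma(p+a)=\partial\sigma(p)+\tau a$ for $a\in\Z^2$. The Monge--Amp\`ere mass of a half-open unit square is therefore $\tau^2$. By the corollary, the horizontal facet has area at least $\tau^2-\pi^2$.

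\medskip

\textbf{4.} Some hypothesis on the interaction is necessary. The six-vertex model with $a=b=1$, $c>2$ is a Gibbs ensemble of touching paths, and its antiferroelectric phase is a facet with current $(\frac12,\frac12)$ \cite{LW}. Our proof also does not cover weights $g$ with factors $(1-\alpha u^{\pm1})^{-1}$, such as that of the solid-on-solid model. We expect (\ref{MA}) to hold for all log-concave $g$, but we have not proved it.

\section{Proof of the Main Result}

\subsection{Switching}\label{switch}

This subsection applies to any finite weighted bipartite graph with left and right legs. Let $Z_m$ be the total weight of the configurations of flux $m$.

Given two configurations $M,M'$, keep the orientation of $M$ and reverse that of $M'$. Their union $U$, counted with multiplicity, consists of doubled edges and legs, oriented cycles, and oriented \emph{strands} which begin and end with a leg. The pairs $(M,M')$ with a given union correspond to the ways of orienting its cycles and strands. Both $w(M)w(M')$ and $m(M)+m(M')$ depend only on $U$.

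Call a strand \emph{crossing} if it joins a left leg to a right leg. Then $m(M)-m(M')$ is the number of crossing strands directed to the right minus the number directed to the left. Suppose $U$ has $n$ crossing strands and $c$ other strands and cycles. The number of pairs with union $U$ and $m(M)-m(M')=k$ is
\[
2^c\binom n{(n+k)/2}.
\]
Binomial coefficients decrease away from the middle, so
\begin{equation}\label{logconc}
Z_kZ_l\le Z_{k-1}Z_{l+1}\qquad\text{for }k>l .
\end{equation}
Thus $Z_m$ is log-concave and has no internal zeros.

Let $Z_m^\times$ be the total weight of the pairs with $m(M)=m(M')=m$ that have a crossing strand. For such pairs $n$ is even and positive, so $\binom n{n/2}\le2\binom n{n/2+1}$. Hence
\begin{equation}\label{cross}
Z_m^\times\le2\,Z_{m+1}Z_{m-1}.
\end{equation}

\subsection{The twist}

We prove \textbf{i)}. Absorb the factor $e^{bd_2(e)/L}$ into $w(e)$, so that we may take $b=0$.

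For a configuration $M$ on the cylinder define $Y(M)\in\Z/L\Z$ by
\[
Y(M)=\sum\pm\,x_2(\text{outer end of }e).
\]
The sum is over the right legs $e\in M$, with the plus sign for those pointing outwards. Rotating the cylinder by one cell preserves $w$, $S$ and the flux $m$, and adds $m$ to $Y$. As $L$ does not divide $m$,
\[
\sum_{M:\ m(M)=m}w(M)\,e^{i\pi S(M)/L}\,e^{-2\pi iY(M)/L}=0 .
\]
Subtract the squared modulus of this sum from $|Z_m(i\pi)|^2$. With primes referring to $M'$, we get
\begin{equation}\label{diffsum}
|Z_m(i\pi)|^2=\sum_{M,M'}w\,w'\left[e^{i\pi(S-S')/L}-e^{i\pi(S-S')/L}\,e^{-2\pi i(Y-Y')/L}\right],
\end{equation}
where both configurations have flux $m$.

The difference $S-S'$ is the total displacement, in the second coordinate, along all oriented cycles and strands. The difference $Y-Y'$ is the sum of the positions where strands exit on the right, minus the sum of the positions where they enter on the right.

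Suppose the pair has no crossing strand. Let $\Delta$ be the total displacement along the strands with both ends on the right. Then $Y-Y'\equiv\Delta$ modulo $L$, and the second term in the bracket equals
\[
e^{i\pi(S-S'-2\Delta)/L}.
\]
This is the first term for the pair obtained by reversing all those strands. The reversal is an involution that preserves the weight and both fluxes. Hence the pairs without crossing strands cancel in (\ref{diffsum}).

For the remaining pairs the bracket has modulus at most $2$. So $|Z_m(i\pi)|^2\le2Z_m^\times$, and (\ref{cross}) gives (\ref{key}). $\square$

\subsection{The thermodynamic limit}

A matching of the plane cannot always be closed up on a cylinder. We get around this by adding edges of small weight, which is harmless because \textbf{i)} holds for every graph.

Let $k$ be a large constant depending only on $G$. Add to each cell $k$ pairs of new vertices, one black and one white in each pair, joined by an edge of weight $1$. Join each new vertex to every other vertex of the opposite color, old or new, in the same or an adjacent cell, by an edge of weight $\eps\in(0,1)$. A superscript $\eps$ refers to this graph. From now on $T=L^2$.

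\begin{lemma}\label{limit}
There is a sequence $\eps_L\to0$ such that the functions
\[
\Psi_L(m/L,B)=\frac1{LT}\log Z^{\eps_L}_m(LB)
\]
converge to $\Psi$ uniformly on compact subsets of $I\times\R$.
\end{lemma}

\noindent\emph{Proof.} For $\bB=(B_1,B_2)$ put
\[
P_L^\eps(\bB)=\frac1{LT}\log\sum_me^{B_1Tm}Z_m^\eps(LB_2).
\]

\textbf{1.} \emph{Upper bound.} We have $Tm(M)=\sum_{e\in M}d_1(e)+O(L)$. Lift the corresponding Gibbs measure on the cylinder to the plane, and shift it by a uniformly chosen cell of the $T\times L$ rectangle. Any limit point is an invariant measure on perfect matchings. By subadditivity of entropy,
\[
\limsup_{L\to\infty}P_L^\eps(\bB)\le R^\eps(\bB).
\]
Under a maximizer for $R^\eps$, the edges of weight $\eps$ have density $O(1/|\log\eps|)$. So a limit of maximizers as $\eps\to0$ uses only the edges of $G$ and the edges inside the new pairs. Upper semicontinuity of entropy gives $R^\eps\downarrow R$.

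\textbf{2.} \emph{Lower bound.} We show that $\liminf_LP^\eps_L(\bB)\ge R(\bB)$ for each fixed $\eps$. Let $\mu$ be an ergodic maximizer for $R(\bB)$, with current $j$, and let $M$ have law $\mu$. Keep the edges of $M$ with both ends in the rows $0,\dots,L-1$.

Let $m_t$ be the flux of the kept edges between the columns $t$ and $t+1$. The uncovered vertices of the strip lie within distance $r$ of its sides, and
\[
m_t-m_{t-1}=\#\{\text{uncovered black in column }t\}-\#\{\text{uncovered white in column }t\}.
\]
So these increments are bounded. The average of $m_t$ over $\lfloor\sqrt L\rfloor$ consecutive columns therefore differs from each of its terms by $O(\sqrt L)$. By the mean ergodic theorem, this average is $j_1L+o(L)$ in $L^1(\mu)$. Put $m=\lfloor j_1L\rfloor$ and $D_t=m-m_t$. For an integer $C_0$ depending only on $G$,
\[
|D_t|\le C_0L,\qquad|D_t-D_{t-1}|\le C_0,\qquad\E|D_t|=o(L)\ \text{ uniformly in }t .
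\]

We now construct an integer flow on the cells of the cylinder which carries the missing flux $D_t$. For $0\le y\le L$ let
\[
\psi(t,y)=\operatorname{sgn}(D_t)\,(|D_t|-C_0y)_+ .
\]
Send $\psi(t,y)-\psi(t,y+1)$ units from $(t,y)$ to $(t+1,y)$, for $0\le y<L$. Send $\psi(t,y)-\psi(t-1,y)$ units from $(t,y-1)$ to $(t,y)$, for $1\le y<L$. This flow has divergence $D_t-D_{t-1}$ at $(t,0)$, and zero elsewhere. Add a unit flow along the column, of length at most $r$, from each uncovered white vertex to the cell $(t,0)$, and from that cell to each uncovered black vertex.

The resulting flow is bounded by a constant and has total mass $O(\sum_{t=0}^T(|D_t|+1))$. In each cell,
\[
\text{outflow}+\#\{\text{uncovered black}\}=\text{inflow}+\#\{\text{uncovered white}\}.
\]
Choose $k$ larger than any possible value of the two sides. In each cell, open as many new pairs as this common value. Match their white vertices along the outgoing units and to the uncovered black vertices. Match their black vertices along the incoming units and to the uncovered white vertices. Match the other new pairs internally.

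We obtain a configuration of flux $m$ on the cylinder, in which the expected number of edges of weight $\eps$ is $o(LT)$. It determines $M$ in the rectangle except near the sides, so its entropy is at least $LT\,h(\mu)-O(T)$. The logarithm of a partition function is at least the entropy plus the expected logarithm of the weight. This proves the lower bound.

\textbf{3.} \emph{Fixing the flux.} By steps 1 and 2, we can let $\eps_L\to0$ so slowly that $P_L^{\eps_L}(\bB)\to R(\bB)$ for all rational $\bB$. By convexity this then holds for all $\bB$.

By (\ref{logconc}), the linear interpolation of $-\Psi_L(\cdot,B_2)$ is convex. There are only $O(L)$ values of $m$, so its Legendre transform is $P_L^{\eps_L}(\cdot,B_2)+o(1)$. This converges to $R(\cdot,B_2)$, the Legendre transform of $-\Psi(\cdot,B_2)$. Pointwise convergence of the transforms to a finite function implies locally uniform convergence of the functions in the interior of the limiting domain \cite[Theorems 7.17 and 11.34]{RW}. Finally, the functions $\Psi_L$ are uniformly Lipschitz in $B$. $\square$

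\subsection{The maximum principle}

We prove \textbf{ii)}. Let $K$ be a closed square in $(I\setminus\Z)\times\R$, with center $(\rho_0,B_0)$ and side $2\delta$. Let $Q(\rho,B)$ be a real quadratic polynomial such that $\Psi-Q$ has a strict maximum over $K$ at the center. We will show that
\begin{equation}\label{visc}
Q_{\rho\rho}+\pi^2Q_{BB}\ge0 .
\end{equation}
For a continuous function, this condition on all such $Q$ is equivalent to subharmonicity in $B+i\pi\rho$.

Write $Z_m=Z_m^{\eps_L}$. Let $a_L$ be the maximum of $\Psi_L-Q$ over the points of $K$ with $\rho\in L^{-1}\Z$. Suppose it is attained at $(\rho_L,B_L)$, where $\rho_L=m/L$. By Lemma \ref{limit} this point tends to the center. On the sides $B=B_0\pm\delta$ we have $\Psi_L-Q\le a_L-c$ for large $L$, with a fixed $c>0$.

Consider the entire function
\[
f(\zeta)=Z_m(L\zeta)\,e^{-LT\,Q(\rho_L,\zeta)}
\]
on the thin rectangle $|\Re\zeta-B_0|\le\delta$, $|\Im\zeta|\le\pi/L$. Note that
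\[
|Z_m(LB+iL\theta)|\le Z_m(LB),\qquad
\Re\,Q(\rho,B+i\theta)=Q(\rho,B)-\tfrac12\theta^2Q_{BB}.
\]
On the two short sides, therefore, $|f|\le\exp LT(a_L-c+O(L^{-2}))$. On the other hand, $|f(B_L)|=e^{LTa_L}$. By the maximum modulus principle, $|f|\ge e^{LTa_L}$ at some point of a long side. By conjugation symmetry we may take it on the upper side. So for some $B$ with $|B-B_0|\le\delta$,
\[
\frac2{LT}\log|Z_m(LB+i\pi)|\ \ge\ 2a_L+2Q(\rho_L,B)-\frac{\pi^2}{L^2}\,Q_{BB}.
\]
Since $\rho_L\notin\Z$, part \textbf{i)} bounds the left side by
\[
\Psi_L\big(\rho_L+\tfrac1L,B\big)+\Psi_L\big(\rho_L-\tfrac1L,B\big)+\frac{\log4}{LT}
\ \le\ 2a_L+2Q(\rho_L,B)+\frac{Q_{\rho\rho}}{L^2}+\frac{\log4}{LT}.
\]
Comparing the two lines gives $Q_{\rho\rho}+\pi^2Q_{BB}\ge-(L/T)\log4$. As $L/T\to0$, this proves (\ref{visc}). $\square$

\subsection{The Monge--Amp\`ere inequality}

We prove \textbf{iii)}. Fix an open interval $J$ whose closure lies in $I\setminus\Z$. Let $\Psi^\delta$ be a mollification of $\Psi$ at scale $\delta$, plus the term $\delta(B^2-\pi^2\rho^2)$. On $J\times\R$ it is smooth and concave in $\rho$, and it satisfies
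\[
\Psi^\delta_{BB}\ge2\delta,\qquad\Psi^\delta_{\rho\rho}+\pi^2\Psi^\delta_{BB}\ge0 .
\]
The function $\sigma^\delta(\rho,s)=\max_B[Bs-\Psi^\delta(\rho,B)]$ is smooth and convex. In terms of the derivatives of $\Psi^\delta$ at the maximizing $B$,
\[
\sigma^\delta_{ss}=\frac1{\Psi^\delta_{BB}},\qquad
\sigma^\delta_{\rho s}=-\frac{\Psi^\delta_{\rho B}}{\Psi^\delta_{BB}},\qquad
\sigma^\delta_{\rho\rho}=-\Psi^\delta_{\rho\rho}+\frac{(\Psi^\delta_{\rho B})^2}{\Psi^\delta_{BB}}.
\]
Hence $\det D^2\sigma^\delta=-\Psi^\delta_{\rho\rho}/\Psi^\delta_{BB}\le\pi^2$.

If $(\rho,s)$ is interior to $N$, then $Bs-\Psi(\rho,B)\to-\infty$ as $|B|\to\infty$. The maximizers therefore stay bounded as $\delta\to0$, and $\sigma^\delta(\rho,s)\to\sigma(\rho,s)$. Weak continuity of Monge--Amp\`ere measures gives (\ref{MA}) on the part of the interior of $N$ where $j_1\notin\Z$.

Exchanging the two axes gives (\ref{MA}) where $j_2\notin\Z$. These two sets cover $N^*$. A facet of $R$ with gradient $j$ is contained in $\partial\sigma(\{j\})$, which has zero area for $j\in N^*$. $\square$

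\subsection{Differentiability}\label{diff}

We use a theorem of Aleksandrov \cite{A}, see also \cite[Chapter 2]{F}: a convex function on a planar disc whose Monge--Amp\`ere measure is at least a positive multiple of area is strictly convex.

Suppose that $\sigma$ is not differentiable at $j\in N^*$. Then $\partial\sigma(\{j\})$ contains a segment, on which $R$ is affine. Let $\bB$ be its midpoint. The set $\partial R(\{\bB\})$ is compact and convex, it contains $j$, and $\sigma$ is affine on it. We must show that it is not contained in $N^*$.

If it were, then by upper semicontinuity of the subdifferential $\partial R(O)\subset N^*$ for a small disc $O$ around $\bB$. Every compact $E\subset O$ satisfies $E\subset\partial\sigma(\partial R(E))$. So (\ref{MA}) gives $|\partial R(E)|\ge\pi^{-2}|E|$. By Aleksandrov's theorem $R$ is strictly convex in $O$, a contradiction.

A differentiable convex function is $C^1$. This proves \textbf{iv)} and completes the proof of Theorem \ref{main}. $\square$

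\section{Continuous Time}

Nonintersecting paths in continuous time are the world lines of hard-core bosons. Let $X$ be a finite set, and let
\[
H=-\sum_{x\ne y}t_{xy}\,a_x^\dagger a_y+\sum_xv_x\,a_x^\dagger a_x,\qquad t_{xy}=t_{yx}\ge0,\quad v_x\in\R,
\]
act on functions of subsets of $X$. This is the spin-$\frac12$ XY ferromagnet in an arbitrary field along the third axis. Denote by $E_0(n)\le E_1(n)$ the two lowest eigenvalues with $n$ particles, counted with multiplicity.

\begin{theorem}\label{quantum}
\textbf{i)} For $0<n<|X|$,
\[
0\le E_0(n+1)+E_0(n-1)-2E_0(n)\le E_1(n)-E_0(n).
\]

\textbf{ii)} Let $X=(\Z/L\Z)\times\{1,\dots,k\}$, and let $t$ and $v$ be invariant under rotations. Put $\varkappa=L^{-1}\sum_{x,y}t_{xy}d_{xy}^2$, where $d_{xy}$ is the distance along $\Z/L\Z$. If $L$ does not divide $n$, then
\[
E_0(n+1)+E_0(n-1)-2E_0(n)\le\frac{\pi^2\varkappa}L .
\]
\end{theorem}

\noindent\textbf{Comments.} 1. For fixed couplings of finite range, \textbf{ii)} shows that the limiting energy per cell satisfies $0\le e''(\rho)\le\pi^2\varkappa$ between consecutive integers. So the density, as a function of the chemical potential, has no plateau at a fractional value.

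\medskip

\noindent 2. The Lieb--Schultz--Mattis argument alone allows such a plateau if the translation symmetry is broken \cite{OYA}. Part \textbf{i)} is what excludes this. It is an equality for the open nearest-neighbor chain, which is a system of free fermions.

\medskip

\noindent 3. The theorem extends to the Bose--Hubbard model with repulsion $U\sum_xn_x^2$, $U\ge0$. Replace each site by $q$ copies. Put hopping $t_{xy}/q$ between copies of different sites and hopping $U$ between copies of the same site. Ground states can be taken symmetric in the copies, and restricting to symmetric vectors can only increase $E_1$. On these vectors $H+Uqn$ tends to the Bose--Hubbard Hamiltonian as $q\to\infty$, and the term linear in $n$ cancels in \textbf{i)}. The proof of \textbf{ii)} then applies with $\langle a_x^\dagger a_y\rangle\le n/L$, which multiplies the bound by $2n/L$.

\medskip

\noindent\emph{Proof.} Fix $\tau>0$ and a large integer $T$. Put $A_{xx}=1-\tau v_x/T$, and $A_{xy}=\tau t_{xy}/T$ for $x\ne y$. Consider nonintersecting paths on $\{0,\dots,T\}\times X$ with step weights $A_{xy}$. Encode them as matchings as in Section \ref{def}, with left legs at the black vertices of the first layer and right legs at the white vertices of the last. The flux is the number of paths.

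Let $K_T(\xi,\eta)$ be the total weight of the families that start on the set $\xi$ and end on the set $\eta$. The one-step transfer matrix consists of the permanental minors of $A$, and equals $1-\tau H/T+O(T^{-2})$. Hence $K_T\to e^{-\tau H}$ as $T\to\infty$. The partition functions $Z_n$ converge to the sums of the entries of $e^{-\tau H}$ in the $n$-particle sector. These lie between $e^{-\tau E_0(n)}$ and $2^{|X|}e^{-\tau E_0(n)}$. The first inequality in \textbf{i)} now follows from (\ref{logconc}) as $\tau\to\infty$.

Take a pair of configurations with boundary sets $(\xi,\eta)$ and $(\xi',\eta')$, all of size $n$. If it has no crossing strand, reversing the strands with both ends on the right exchanges $\eta$ and $\eta'$ and preserves the weight. By (\ref{cross}),
\[
|K_T(\xi,\eta)K_T(\xi',\eta')-K_T(\xi,\eta')K_T(\xi',\eta)|\le2\,Z_{n+1}Z_{n-1}.
\]
In the limit $T\to\infty$, the left side is the modulus of an entry of the exterior square of $e^{-\tau H}$ in the $n$-particle sector. That matrix has norm $e^{-\tau(E_0(n)+E_1(n))}$. Therefore
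\[
e^{-\tau(E_0(n)+E_1(n))}\le C_X\,e^{-\tau(E_0(n+1)+E_0(n-1))},
\]
where $C_X$ depends only on $|X|$. Letting $\tau\to\infty$ proves \textbf{i)}.

For \textbf{ii)} we follow \cite{LSM}. By the Perron--Frobenius theorem and averaging, there is a normalized ground state $\psi\ge0$ that is invariant under rotations. Multiply it by $\exp(2\pi i\sum_{x\in\xi}x_1/L)$, where $x_1\in\Z/L\Z$ is the first coordinate. Under a unit rotation the new vector acquires the phase $e^{\pm2\pi in/L}\ne1$, so it is orthogonal to $\psi$. Since $0\le\langle\psi,a_x^\dagger a_y\psi\rangle\le\frac12$,
\[
E_1(n)-E_0(n)\le\sum_{x\ne y}t_{xy}\Big(1-\cos\frac{2\pi d_{xy}}L\Big)\langle\psi,a_x^\dagger a_y\psi\rangle\le\frac{\pi^2\varkappa}L .
\]
Together with \textbf{i)}, this gives the claim. $\square$

\end{document}
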